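\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{defin}[lem]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}

\newcommand{\eps}{\varepsilon}
\newcommand{\PH}{\mathcal P}
\newcommand{\UU}{\mathcal U}
\newcommand{\OO}{\mathcal O}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\EE}{\mathbb E}
\DeclareMathOperator{\dist}{dist}

\title{Measures of Maximal Entropy of Partially Hyperbolic Diffeomorphisms with One-Dimensional Center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find a $C^1$-open and dense set of partially hyperbolic diffeomorphisms with one-dimensional center in which every $C^2$ diffeomorphism has finitely many ergodic measures of maximal entropy, all of them hyperbolic. Moreover, the center exponents of all ergodic measures of almost maximal entropy are bounded away from zero. It follows that the topological entropy of such a diffeomorphism is approximated by horseshoes. The manifold is arbitrary, and we assume neither a center foliation, nor orientability, nor transitivity.
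\end{abstract}

\section{Introduction}
A partially hyperbolic diffeomorphism with one-dimensional center always has a measure of maximal entropy~\cite{LVY}. It may have infinitely many ergodic ones, all with zero center exponent: multiply an Anosov map by the identity of the circle. This leads to two questions.
\begin{itemize}
\item Are the measures of maximal entropy hyperbolic for an open and dense set of such diffeomorphisms?
\item Are there only finitely many ergodic ones?
\end{itemize}

Positive answers are known for several families. R.~Ures~\cite{Ure} treated maps derived from Anosov. Maps with compact center leaves were studied in~\cite{RRTU} and~\cite{UVY}. Perturbations of time-one maps of Anosov flows, and related maps, were studied in~\cite{BFT} and~\cite{CP}. These works use a global model for the center foliation. Zero exponents are excluded either by a semiconjugacy to a linear map, or by the invariance principle (\cite{AV}, \cite{TY}, \cite{CP}), which needs center leaves that are compact or are not stretched much by the dynamics.

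The closest result that needs no model is due to J.\,C.~Mongez and M.\,J.~Pacifico~\cite{MP}. They prove finiteness when the stable and unstable topological entropies differ. This condition is open but not dense. For instance, the two entropies coincide for every map close to the product above.

In this paper we answer both questions positively in the whole class, with density understood in the $C^1$ topology. To our knowledge this was open. We show that, open and densely, no single measure has full entropy along both strong foliations.

The method shares some ingredients with A.~Okunev's work~\cite{Oku} on Milnor attractors of circle skew products. He obtains a generic property at the continuity points of a semicontinuous function. He perturbs by shifting the fibers, so that the effect has a definite sign. Then he compares the conclusions for the map and for its inverse. We take analogous steps for entropy. The proof rests on
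\begin{itemize}
\item the semicontinuity lemma, together with a closing lemma that retains entropy,
\item shifts along the center whose directions are chosen independently at random in very small balls.
\end{itemize}

\section{Definitions and results}
Let $M$ be a closed Riemannian manifold of dimension $d$. Denote by $\PH$ the set of $C^1$ diffeomorphisms of $M$ with a dominated splitting $TM=E^s\oplus E^c\oplus E^u$, where $E^s\ne0$ is uniformly contracted, $E^u\ne0$ is uniformly expanded, and $\dim E^c=1$. We give $\PH$ the $C^1$ topology. All measures below are invariant probability measures.

\begin{defin}
The \emph{center exponent} of a measure $\nu$ is $\lambda^c(\nu)=\int\log\|Df|_{E^c}\|\,d\nu$. An ergodic measure is \emph{hyperbolic} if $\lambda^c(\nu)\ne0$. A \emph{measure of maximal entropy} is a measure with $h(f,\nu)=\htop(f)$.
\end{defin}

\begin{defin}[\cite{LY}, \cite{HHW}]
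The \emph{unstable entropy} $h^u(f,\nu)$ is the conditional entropy $H_\nu(\xi\mid f\xi)$, where $\xi$ is an increasing measurable partition subordinate to the foliation tangent to $E^u$. The \emph{stable entropy} is $h^s(f,\nu)=h^u(f^{-1},\nu)$. We put
\[
\Theta(f)=\sup_\nu\,\min\bigl(h^s(f,\nu),\,h^u(f,\nu)\bigr).
\]
\end{defin}

\begin{thmA}
There is an open and dense set $\OO\subset\PH$ on which $\Theta(f)<\htop(f)$. For every $C^2$ diffeomorphism $f\in\OO$
\begin{itemize}
\item there is $\eta>0$ such that every ergodic measure with $h(f,\nu)\ge\htop(f)-\eta$ has $|\lambda^c(\nu)|\ge\eta$,
\item there are only finitely many ergodic measures of maximal entropy, and they are hyperbolic.
\end{itemize}
\end{thmA}

\begin{corB}
Let $f\in\OO$ be $C^2$. Then $\htop(f)$ is the supremum of the entropies of the hyperbolic horseshoes of $f$, and $\htop$ is continuous at $f$ in the $C^1$ topology.
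\end{corB}

\section{Sketch of the proof}
Let $H(f)$ be the amount of entropy that survives all $C^0$-small perturbations of $f$. The function $H$ is lower semicontinuous and $\Theta$ is upper semicontinuous, so the set $\OO=\{\Theta<H\}$ is open. A measure with zero center exponent has $h=h^s=h^u$, hence on $\OO$ its entropy is not maximal. The main task is to prove that $\OO$ is dense.

In section~\ref{s:H} we show that a small perturbation turns any ergodic measure into a topological horseshoe of almost the same entropy. So $H=\htop$ at the continuity points of $H$. The argument combines Katok's construction of horseshoes~\cite{Kat} with the choice of returns in the ergodic closing lemma (\cite{Man}, \cite{Cro}). For maps with minimal strong foliations and blenders, such horseshoes exist without a perturbation (\cite{YZ}, \cite{DGS}).

Now let $H(f)=\htop(f)$. Cover $M$ by balls of a very small radius $\rho$. In each ball toss a coin, and accordingly shift the points up or down along the center by about $\eps\rho$. The perturbation has size about $\eps$ in $C^1$, but it tends to zero in $C^0$ as $\rho\to0$, so almost no entropy is lost.

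Follow an orbit that starts on a given unstable leaf and has a given coarse itinerary. The height at which it enters a ball is determined, up to a small error, by the coins it has already met. So this height is independent of the coin of the new ball. We deduce in section~\ref{s:rand} that for a measure of almost maximal unstable entropy the coin is uncorrelated with the height \emph{before} the shift. For the inverse map the same statement says that, if the stable entropy is almost maximal, the coin is uncorrelated with the height \emph{after} the shift. The two conclusions are incompatible, because the height changes in the direction shown by the coin. This may be seen as a substitute, at one finite scale, for the entropy form of the invariance principle~\cite{TY}.

\section{Notation}
In sections~\ref{s:prel}--\ref{s:rand} a map $f\in\PH$ is fixed, and $E^s,E^c,E^u$ are its bundles.
\begin{description}
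\item[$c(x),\ m(x)$] are the norm of $Df|_{E^c(x)}$ and the smallest expansion of $Df|_{E^u(x)}$.
\item[$\lambda<1$:] we use an adapted metric~\cite{Gou}, for which
\[
\|Df|_{E^s}\|\le\lambda\min(1,c),\qquad \max(1,c)\le\lambda m .
\]
\item[$\Lambda\ge3$] is a Lipschitz constant for $g^{\pm1}$, for all $g$ near $f$.
\item[$\|v\|$] is $\max(|v^s|,|v^c|,|v^u|)$ for a tangent vector $v=v^s+v^c+v^u$. We write $v^{cs}=v^s+v^c$. Thus $\|Df\,v^{cs}\|\le c\|v^{cs}\|$.
\item[$W^u_\delta(p)$] is the closed $\delta$-ball around $p$ in the unstable leaf of the map $g$ under consideration.
\item[$S_n\varphi$] is the Birkhoff sum $\varphi+\varphi\circ g+\dots+\varphi\circ g^{n-1}$.
\item[$C$] denotes constants that depend only on $f$ and may change from line to line.
\item[$H(f)$] is $\sup_{\mathcal V}\inf_{g\in\mathcal V}\htop(g)$, where $\mathcal V$ runs over the $C^0$ neighborhoods of $f$ among homeomorphisms. Clearly $H(f)=H(f^{-1})\le\htop(f)$, and $H$ is lower semicontinuous in $C^0$, hence in $C^1$.
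\end{description}

\section{Preliminaries}\label{s:prel}
We use the following known facts. Recall also that $\htop>0$ on $\PH$, since unstable disks grow exponentially.

\begin{lem}\label{known}
Let $g\in\PH$.
\begin{enumerate}
\item \textup{(\cite{LY}, \cite{HHW})} If $g$ is $C^2$ and $\nu$ is ergodic, then $h(g,\nu)\le h^u(g,\nu)+\max(\lambda^c(\nu),0)$.
\item \textup{(\cite{Yan})} The function $(g,\nu)\mapsto h^u(g,\nu)$ is upper semicontinuous for the $C^1$ and weak-$*$ topologies. Hence $\Theta$ is upper semicontinuous.
\item \textup{(\cite{HWZ})} For continuous $\varphi$, the supremum of $h^u(g,\nu)+\int\varphi\,d\nu$ is the unstable pressure of $\varphi$. This is the growth rate of the largest sums $\sum_{x\in E}e^{S_n\varphi(x)}$ over subsets $E$ of a local unstable leaf that are $(n,\delta')$-separated in the leaf metric, taken in the limit $\delta'\to0$ and maximized over the leaves.
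\item \textup{(\cite{LVY})} The function $\htop$ is upper semicontinuous on $\PH$.
\end{enumerate}
\end{lem}

Fix a small $C^1$ neighborhood $\UU$ of $f$ and a small $\delta_0>0$. They are chosen so that each $g\in\UU$ expands the leaf metric of its unstable foliation, and so that the statements of this section hold. Let $D_q=\exp_q\{v\in E^u(q):|v|\le\delta_0\}$. Call a pair of nearby points $x,x'$ \emph{horizontal} if $v=\exp_x^{-1}x'$ satisfies $\|v^{cs}\|\le\|v^u\|$. Any two points of $D_q$ form a horizontal pair. By domination, each $g\in\UU$ takes nearby horizontal pairs to horizontal pairs.

For $\delta\le\delta_0$, an \emph{$n$-set} of $g$ is a subset $E$ of some $W^u_\delta(p)$ such that the points of $g^nE$ are more than $\delta$ apart in the leaf metric. Put $Z_n(\varphi)=\sup_E\sum_{x\in E}e^{S_n\varphi(x)}$, where $E$ runs over the $n$-sets.

\begin{lem}\label{press}
For all $g\in\UU$, $n\ge1$, continuous $\varphi$, and all measures $\nu$,
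\[
h^u(g,\nu)+\int\varphi\,d\nu\le\frac1n\log Z_n(\varphi).
\]
\end{lem}
\begin{proof}
Let $E$ be an $(n+k)$-set. Go through its points in decreasing order of $S_n\varphi$. Select a point unless its $g^n$-image is within leaf distance $\delta$ of the image of a point already selected. The selected points form an $n$-set. Each $x\in E$ can be assigned to a selected $x'$ with $S_n\varphi(x)\le S_n\varphi(x')$ and $g^nx\in W^u_\delta(g^nx')$. The $g^n$-images of the points assigned to $x'$ form a $k$-set. Thus $Z_{n+k}\le Z_nZ_k$.

The leaves have bounded geometry and are expanded by $g$. So an $(n,\delta')$-separated subset of $W^u_\delta(p)$ is a union of $n$-sets whose number is bounded independently of $n$. It remains to apply Lemma~\ref{known}(3).
\end{proof}

\begin{lem}\label{few}
Let $\delta$ be small and $g\in\UU$. If the points of an $n$-set stay within $3\delta$ of each other at times $0,\dots,n-1$, then there are at most $C$ of them.
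\end{lem}
\begin{proof}
Small leaf distances are comparable with distances in $M$. By induction, the leaf distances between the points are at most $C\delta$ at times $0,\dots,n-1$. So at time $n$ the points form a $\delta$-separated subset of a leaf ball of radius $C\Lambda\delta$.
\end{proof}

The next lemma replaces unstable leaves, which depend on $g$, by the disks $D_q$, which do not.

\begin{lem}\label{proj}
There is $\lambda_1<1$ with the following property. Let $g\in\UU$, $x\in W^u_{\delta_0}(p)$ and $\dist(q,g^{-n'}p)\le r$. Suppose that $e=C(\lambda_1^{n'}\Lambda^n+r\Lambda^{n'+n})$ is small. Then there is $\tilde x\in D_q$ such that
\[
\dist(g^{k+n'}\tilde x,\,g^kx)\le e\qquad\text{for }-n'\le k\le n.
\]
\end{lem}
\begin{proof}
Take $\tau>1$ with $\lambda_1=\tau^2\lambda<1$, and write $x_k=g^kx$. Every $g\in\UU$ has a locally invariant family of plaques of uniform size, tangent to a thin cone around $E^s\oplus E^c$ (\cite[Theorem~5.5]{HPS}). Measure the distance from $x_k$ to a nearby point $y$ by $\|\exp_{x_k}^{-1}y\|$. If $\UU$ and $\delta_0$ are small, $g$ multiplies this distance by at most $\tau c(x_k)$ for $y$ in the plaque of $x_k$, and by at least $m(x_k)/\tau$ for $y$ in the local unstable leaf. Hence
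\[
\dist(x_{-n'},q)\le r+C\prod_{-n'\le k<0}\tau/m(x_k).
\]
The plaque of $x_{-n'}$ meets $D_q$ at a point $\tilde x$ whose distance from $x_{-n'}$ is at most $C$ times this bound. Iterate it. Up to time $0$ use $\tau^2c/m\le\lambda_1$ and $\tau/m\le\lambda_1$, and after that use the Lipschitz constant $\Lambda$.
\end{proof}

Finally we recall the perturbation lemma behind Pugh's closing lemma. For a cube $Q$ in a chart, $sQ$ denotes the concentric cube that is $s$ times as large.

\begin{lem}[\cite{PR}; {\cite[Chapter~3]{Cro}}]\label{pugh}
Let $\eps,\zeta>0$, and let $p_0$ be a non-periodic point of $f$. There are $N_0$ and a chart around $p_0$ with the following property. If $Q$ is a small cube near $p_0$ and $x,y\in Q$, then there is a diffeomorphism $f_1$, $\eps$-close to $f$ in $C^1$, that equals $f$ outside $\bigcup_{0\le k<N_0}f^k((1+\zeta)Q)$ and satisfies $f_1^{N_0}(y)=f^{N_0}(x)$.
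\end{lem}

\section{Generically $H=\htop$}\label{s:H}

\begin{lem}\label{generic}
The maps with $H(f)=\htop(f)$ form a residual subset of $\PH$.
\end{lem}
\begin{proof}
By the semicontinuity lemma, the continuity points of $H$ form a residual set. At such a point Lemma~\ref{horse} below gives $H(f)\ge h(f,\mu)$ for every ergodic $\mu$. The variational principle gives $H(f)\ge\htop(f)$.
\end{proof}

\begin{lem}\label{horse}
Let $\mu$ be ergodic, $h(f,\mu)>0$, and $\theta>0$. Every $C^1$ neighborhood of $f$ contains a map $g$ with $H(g)>h(f,\mu)-\theta$.
\end{lem}
\begin{proof}
We find many orbit segments that begin almost at one point and end almost at another one. A single perturbation closes them all, and a weak contraction along their common beginning makes the closing robust.

\emph{Step 1. Constants.}
Passing to $f^{-1}$ if necessary, assume that $\lambda^c(\mu)\le0$. Choose $\beta\in[0,1)$ such that the function $a=(1-\beta)\log c+\beta\log m$ has zero integral. Then
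\[
\log c\le a\le\log m-a_0,\qquad a_0=(1-\beta)|\log\lambda|>0 .
\]
Fix a small $\eps\in(0,1/7)$; the map $g$ will be $C\eps$-close to $f$. Then fix $\kappa>0$ such that
\[
\kappa<\eps/5,\qquad 8\kappa<a_0,\qquad 2\kappa+40d\kappa\eps^{-1}\log\Lambda<\theta.
\]

There are $\delta,b>0$ and a set $\Gamma$ of positive measure, without periodic points, such that for all $x\in\Gamma$, all large $n$ and all small $s$ (uniformly in $x$)
\begin{itemize}
\item $|\sum_{k<n}a(f^kx)|\le\kappa n$,
\item the Bowen ball $B_n(x,\delta)$ has measure at most $e^{-(h(f,\mu)-\kappa)n}$,
\item if $j\ge1$ and $\dist(f^jx,x)\le s$, then $j\ge s^{-b}$.
\end{itemize}
The first two properties come from the theorems of Birkhoff and Brin--Katok~\cite{BK}. For the third, recall that the first return time of $x$ to $B_n(x,\delta)$ grows exponentially, at a rate that tends to $h(f,\mu)$ as $\delta\to0$~\cite{DW}. This Bowen ball contains the ball of radius $\delta\Lambda^{-n}$.

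\emph{Step 2. Many returns with the same ends.}
Choose $\zeta>0$ with $(1+2\zeta)^{d+2}\le1.1$. Apply Lemma~\ref{pugh} at a point $p_0\in\Gamma$ of the support of $\mu|_\Gamma$. For almost every $p\in\Gamma$ near $p_0$, the cubes $Q$ of small radius $r$ centered at $p$ satisfy
\[
\mu(Q)\ge r^{d+1},\qquad \mu(Q\setminus\Gamma)\le0.1\,\mu(Q).
\]
Fix such a $p$, and put $Q'=(1+\zeta)Q$, $Q''=(1+2\zeta)Q$. There are arbitrarily small $r$ with $\mu(Q'')\le1.1\,\mu(Q)$, since otherwise $\mu(Q)=O(r^{d+2})$ along a geometric sequence of radii. From now on $r\to0$ along such values.

The first return map to $Q''$ preserves $\mu|_{Q''}$. So the points of $Q\cap\Gamma$ whose first return to $Q''$ lies in $Q$ have measure at least $r^{d+1}/2$. Their return times are at least $r^{-b/2}$. The sum of $e^{-\kappa n}$ over $n\ge r^{-b/2}$ is smaller than $r^{d+1}/2$. Hence, for some $n\ge r^{-b/2}$, the set $X$ of these points with return time $n$ has measure at least $e^{-\kappa n}$.

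Put $\ell=\lceil4\kappa n/\eps\rceil$. Then $N_0<\ell<n$ and $\Lambda^{-\ell}=o(r)$. Cut $M$ into at most $C\Lambda^{5d\ell}$ pieces of diameter at most $\Lambda^{-5\ell}$. We get a subset $X'\subset X$ of measure at least $C^{-1}e^{-\kappa n}\Lambda^{-10d\ell}$ such that $X'$ and $f^nX'$ both have diameter at most $\Lambda^{-5\ell}$. Let $Y$ be a maximal $(n,\delta)$-separated subset of $X'$. The Bowen balls around its points cover $X'$, so for small $r$
\begin{equation}\label{e:Y}
\tfrac1n\log|Y|>h(f,\mu)-\theta .
\end{equation}
We also have
\begin{equation}\label{e:iso}
\dist(f^jy,\,f^kQ')>3\Lambda^{-2\ell}\qquad\text{for }y\in X,\ \ 0\le k<\ell,\ \ k<j<n .
\end{equation}
Indeed, otherwise $f^{j-k}y$ is within $3\Lambda^{-\ell}$ of $Q'$. Then it lies in $Q''$, although $0<j-k<n$.

\emph{Step 3. The perturbation.}
Fix $x\in Y$ and put $w_0=f^nx$. Lemma~\ref{pugh} gives $f_1$ with $f_1^{N_0}(w_0)=f^{N_0}(x)$. Let $w_k=f_1^k(w_0)$ for $0\le k<\ell$. The sets $f^kQ'$, $k<N_0$, are disjoint, so $f_1$ maps each of them onto its $f$-image. Together with~\eqref{e:iso} this gives $w_k\in f^kQ'$ for all $k<\ell$, and $w_k=f^kx$ for $k\ge N_0$. It also shows that the balls of radius $\Lambda^{-2\ell}$ around the points $w_k$ are disjoint.

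Use normal coordinates at $w_k$ and at $f_1(w_k)$, and identify the tangent spaces at the nearby points $f(w_k)$ and $f_1(w_k)$ by parallel transport. On the ball around $w_k$, the map $f_1$ fixes the origin and its derivative is $C\eps$-close to $e^{-\eps}Df(w_k)$. By a cut-off, replace $f_1$ with this linear map on the ball of half the radius. Do this for every $k<\ell$. The resulting diffeomorphism $g$ is $C\eps$-close to $f$.

\emph{Step 4. The horseshoe.}
For $y\in Y$ extend the sequence $w_0,\dots,w_{\ell-1}$ by $w_k=f^ky$ for $\ell\le k<n$, and by $w_n=w_0$. By~\eqref{e:iso}, $g=f$ on the ball of radius $\Lambda^{-2\ell}$ around each $w_k$ with $\ell\le k<n$. The sequence is a pseudo-orbit of $g$ with two jumps, each of size at most $\Lambda^{-4\ell}$. For small $r$, all partial sums of the numbers $a(w_k)$ are at most $2\kappa n$ in absolute value. Therefore
\[
s=\frac1n\Bigl(\eps\ell-\sum_{k<n}a(w_k)\Bigr)\in[\kappa,7\kappa].
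\]
Define radii by
\[
r_0=\Lambda^{-3\ell},\qquad r_{k+1}=r_k\exp\bigl(a(w_k)+s-\eps\,1_{\{k<\ell\}}\bigr).
\]
Then $r_n=r_0$ and $|\log(r_k/r_0)|\le14\kappa n\le\frac\ell2\log\Lambda$. So the radii are much larger than the jumps and much smaller than $\Lambda^{-2\ell}$.

Consider the boxes $R_k=\exp_{w_k}\{\|v\|\le r_k\}$, and rescale each of them to unit size. In these coordinates $g|_{R_k}$ differs by $o(1)$ from a linear map that respects the splitting. This map has norm at most $ce^{-a-s}\le e^{-\kappa}$ on $E^s\oplus E^c$. It expands $E^u$ by at least $me^{-a-s}\ge e^{\kappa}$. Thus $g(R_k)$ crosses $R_{k+1}$; that is, we have a covering relation in the sense of~\cite{ZG}.

We have built $|Y|$ loops of covering relations, all of length $n$ and all based at the same box $R_0$. Covering relations persist under $C^0$-small perturbations, and every chain of them is followed by an orbit~\cite{ZG}. Two points of $Y$ move $\delta$ apart at some time in $[\ell,n)$, so different concatenations of the loops give $\delta/2$-separated orbits. Hence $H(g)\ge\frac1n\log|Y|$, and~\eqref{e:Y} finishes the proof.
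\end{proof}

\section{Unstable leaves do not see random signs}\label{s:rand}
In this section $h=\htop(f)$, and $o(\cdot)$ refers to $\rho\to0$. For each small $\rho$ fix a maximal $\rho$-separated set $\{q_i\}\subset M$. Let $\omega=(\omega_i)$ be independent signs, equal to $\pm1$ with probability $1/2$. A function of $(x,\omega)$ is \emph{local} if its value at $x$ depends only on the signs $\omega_i$ with $\dist(q_i,x)\le7\rho$.

\begin{defin}
A \emph{random shift} for $f$ is a local family of diffeomorphisms $P_\omega$, given for all small $\rho$, such that $g_\omega=f\circ P_\omega\in\UU$ and, uniformly in $x$ and $\omega$,
\[
\exp_x^{-1}P_\omega(x)=w+o(\rho)\qquad\text{with }w\in E^c(x),\ |w|\le\rho .
\]
A \emph{test function} is a local function $\Psi(x,\omega)$, given for all small $\rho$, such that $\EE\Psi(x,\cdot)=0$ for every $x$, $|\Psi|\le K$, and $\Psi$ is $K/\rho$-Lipschitz in $x$. The constant $K$ does not depend on $\rho$.
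\end{defin}

Fix a random shift and a test function. Our goal is the following statement.

\begin{lem}\label{main}
Let $\gamma\in(0,K)$, and let $t>0$ be small enough. With probability tending to $1$ as $\rho\to0$, every measure $\nu$ of $g_\omega$ satisfies
\[
h^u(g_\omega,\nu)+t\int\Psi(x,\omega)\,d\nu(x)\le h+t\gamma+o(1).
\]
\end{lem}

We cut time into \emph{windows} $[iL,(i+1)L)$ of length
\[
L=\Bigl\lfloor\frac{\log(1/\rho)}{3\log\Lambda}\Bigr\rfloor,\qquad\text{so that }\Lambda^L\le\rho^{-1/3}.
\]
First we show that shifts in the future have almost no effect on the present unstable coordinate. This is where we use that the shifts go along the center.

\begin{lem}\label{future}
There is an integer $A''$ such that for every $\beta\in(0,1)$, for small enough $\delta$ and then small enough $\rho$, the following holds. Let $(x_k)$ be an orbit of $g_\omega$ and $(x'_k)$ an orbit of $g_{\omega'}$. If $\dist(x_k,x'_k)\le6\delta$ for $0\le k\le A''L$, then $v=\exp_{x_0}^{-1}x_0'$ satisfies
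\[
\|v^u\|\le\beta(\|v^{cs}\|+\rho).
\]
\end{lem}
\begin{proof}
Let $v_k=\exp_{x_k}^{-1}x'_k$. Then $v_{k+1}$ is the sum of $Df(x_k)v_k$, a center vector of length at most $C\rho$, and an error of norm at most $\kappa(\|v_k\|+\rho)$. Here $\kappa\to0$ as $\delta,\rho\to0$. Choose $B\ge1$ with $B+C\le\lambda^{-1/2}B$, and put $\beta'=\beta/B$. Suppose that
\begin{equation}\label{e:cone}
\|v_k^u\|>\beta'(\|v_k^{cs}\|+B\rho).
\end{equation}
Then the error is at most $2\kappa\|v_k^u\|/\beta'$. With $m=m(x_k)$ we obtain
\[
\|v^u_{k+1}\|\ge(m-2\kappa/\beta')\|v_k^u\|,\qquad
\beta'(\|v^{cs}_{k+1}\|+B\rho)\le(\lambda^{1/2}m+2\kappa)\|v^u_k\|.
\]
For small $\kappa$, inequality~\eqref{e:cone} passes to $k+1$, and $\|v_k^u\|$ is multiplied by at least $\lambda^{-1/2}$. If the conclusion fails, then~\eqref{e:cone} holds for $k=0$. Taking $A''$ with $\lambda^{-A''L/2}\ge\rho^{-2}$, we get $\|v^u_{A''L}\|\ge\beta/\rho$, a contradiction.
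\end{proof}

\begin{lem}\label{count}
Let $\gamma\in(0,K)$. There are $\alpha,\delta>0$ and an integer $A$ such that, for $N=AL$, the following holds with probability tending to $1$. Every $N$-set of $g_\omega$ on which $S_N\Psi(\cdot,\omega)\ge\gamma N$ has fewer than $e^{(h-\alpha)N}$ points.
\end{lem}
\begin{proof}
We need a bound that holds on all leaves at once. For this we estimate the probability that $J$ orbits on one leaf all have large sums, where $J$ is a large constant.

\emph{Step 1. Constants and codes.}
Put
\[
\sigma=\frac{\gamma}{16K},\qquad\alpha=\min\Bigl(\frac{\gamma^2}{32K^2},\,\frac{\sigma h}2\Bigr).
\]
Take $\beta$ small compared with $\gamma/K$, and take $\delta$ small enough for Lemmas~\ref{few} and~\ref{future}. Choose $A\ge A''/\sigma$. Then choose a constant $A'$ such that $N'=A'L$ satisfies $\lambda_1^{N'}\Lambda^N\le\rho^2$. Put $N''=A''L$.

Let $\mathcal S$ be a smallest $(L,\delta)$-spanning set for $f$. Then $|\mathcal S|\le e^{(h+o(1))L}$. During one window, an orbit of $g_\omega$ stays within $C\rho^{2/3}$ of an orbit of $f$. So it stays within $\delta+C\rho^{2/3}$ of the $f$-orbit of some point of $\mathcal S$. Choosing such a point for every window, we give each $x$ a \emph{code} in $\mathcal S^A$ for the times $[0,N)$ and a \emph{past code} in $\mathcal S^{A'}$ for the times $[-N',0)$. By Lemma~\ref{few}, at most $C$ points of an $N$-set have the same code.

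Let $\mathcal N$ be a maximal $r$-separated subset of $M$, where $r=\rho^2\Lambda^{-N'-N}$. The number of pairs $(q,u_0)\in\mathcal N\times\mathcal S^{A'}$ is at most $e^{C_1N}$ for some $C_1$ independent of $\rho$. Fix an integer $J>C_1/\alpha$.

\emph{Step 2. A martingale.}
Fix $(q,u_0)$ and codes $u_1,\dots,u_J\in\mathcal S^A$. A \emph{candidate} consists of a sign sequence $\omega'$ and $J$ orbit segments $(x^j_k)_{-N'\le k<N}$ of $g_{\omega'}$ such that
\begin{itemize}
\item $x^j_{-N'}\in D_q$,
\item the $j$-th segment stays within $3\delta$ of the pieces of $f$-orbits prescribed by $(u_0,u_j)$.
\end{itemize}

We reveal the random signs $\omega$ gradually. Go through the pairs $(j,k)$, $1\le j\le J$, $-N'\le k<N-N''$, in lexicographic order. At the step $(j,k)$ choose, by a rule fixed in advance, a candidate whose signs agree with all signs revealed so far. If there is none, stop. Otherwise let $y^j_k$ be the point $x^j_k$ of this candidate, and reveal all $\omega_i$ with $\dist(q_i,y^j_k)\le8\rho$.

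We claim that every candidate that agrees with the signs revealed before the step $(j,k)$ satisfies
\begin{equation}\label{e:pred}
\dist(x^j_k,y^j_k)\le C\beta\rho\le\rho/2 .
\end{equation}
We argue by induction on $k$, comparing such a candidate with the chosen one. Both were consistent with the revealed signs at all earlier steps. So for $k'<k$ their points with index $(j,k')$ lie in the $\rho$-ball around $y^j_{k'}$. By locality their two maps coincide on this ball. Both segments start on $D_q$, so their points form a horizontal pair at all times up to $k$. The segments remain $6\delta$-close for $N''$ more steps. Lemma~\ref{future} now gives $\|v\|=\|v^u\|\le\beta(\|v\|+\rho)$ for the vector $v$ joining them at time $k$. This proves~\eqref{e:pred}.

Call the point $y^j_k$ \emph{new} if it is more than $15\rho$ away from all the earlier points $y$. Let
\[
\Sigma=\sum\Psi(y^j_k,\omega),
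\]
where the sum is over the new points with $k\ge0$. The point $y^j_k$ is determined by the signs already revealed. If it is new, then $\Psi(y^j_k,\omega)$ depends only on signs not yet revealed. So the terms of $\Sigma$ are martingale differences bounded by $K$. By Azuma's inequality
\[
\mathbb P\bigl(\Sigma\ge\gamma JN/2\bigr)\le\exp\Bigl(-\frac{\gamma^2JN}{8K^2}\Bigr)\le e^{-4\alpha JN}.
\]

Say that $(u_1,\dots,u_J)$ is \emph{biased} for $(q,u_0)$ if this event occurs. The expected number of biased tuples is at most $e^{(h-4\alpha+o(1))JN}$. Apply Markov's inequality and sum over $(q,u_0)$, using $\alpha J>C_1$. With probability tending to $1$,
\begin{equation}\label{e:biased}
\text{every pair }(q,u_0)\text{ has at most }e^{(h-2\alpha)JN}\text{ biased tuples.}
\end{equation}
Fix $\omega$ with this property and write $g=g_\omega$. Suppose that $E\subset W^u_\delta(p)$ is an $N$-set on which $S_N\Psi\ge\gamma N$, and that $|E|\ge e^{(h-\alpha)N}$. We will contradict~\eqref{e:biased}.

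\emph{Step 3. Most orbits rarely revisit a ball.}
We choose $z^1,\dots,z^J\in E$ one after another. Suppose $z^1,\dots,z^{j-1}$ are chosen. For $z\in E$, call a time $k\in[0,N)$ \emph{old} if $g^kz$ is within $20\rho$ of
\begin{itemize}
\item a point $g^{k'}z^{j'}$ with $j'<j$ and $-N'\le k'<N$, or
\item a point $g^{k-l}z$ with $l\ge1$ and $k-l\ge-N'$.
\end{itemize}
A window is old if it contains an old time. Modify the code of $z$ as follows: for each old window, record $(k,j',k')$ or $(k,l)$ in place of the element of $\mathcal S$. Throughout such a window, $g^iz$ is within $20\rho^{2/3}$ of $g^{k'+i-k}z^{j'}$ or of $g^{i-l}z$, respectively.

Two points of $E$ are $2\delta$-close at all negative times. If they have the same modified code, then by induction on $i$ they are $(2\delta+C(i+1)\rho^{2/3})$-close at each time $i\in[0,N)$. Since $N=O(\log(1/\rho))$, this bound is less than $3\delta$. So at most $C$ points share a modified code. An old window offers only $e^{o(N)}$ choices. Hence the number of points of $E$ with at least $\sigma A$ old windows is at most
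\[
e^{o(N)}|\mathcal S|^{(1-\sigma)A}\le e^{(h-2\alpha+o(1))N}\le|E|/2 .
\]
The other points have at most $\sigma N$ old times, and they carry at least $|E|/C$ different codes. Choosing $z^j$ among them for $j=1,\dots,J$, we obtain at least
\[
(|E|/C)^J>e^{(h-2\alpha)JN}
\]
different tuples of codes $(u_1,\dots,u_J)$.

\emph{Step 4. These tuples are biased.}
Let $u_0$ be the past code of $p$, and let $q\in\mathcal N$ be within $r$ of $g^{-N'}p$. By Lemma~\ref{proj}, for each $z^j$ there is an orbit segment of $g$ that starts on $D_q$ at time $-N'$ and stays within $C\rho^2$ of the orbit of $z^j$ until time $N$. Together with $\omega$, these segments form a candidate for $(q,u_0,u_1,\dots,u_J)$.

This candidate always agrees with the revealed signs, so the process of Step 2 does not stop. By~\eqref{e:pred},
\[
\dist(y^j_k,g^kz^j)\le C\beta\rho+C\rho^2\le\rho .
\]
Therefore $y^j_k$ is new whenever $k\ge0$ is not an old time of $z^j$. For small $\beta$ we also have $|\Psi(y^j_k,\omega)-\Psi(g^kz^j,\omega)|\le\gamma/4$. Each old time, and each of the last $N''\le\sigma N$ times, causes an error of at most $2K$. Thus
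\[
\Sigma\ge JN(\gamma-\gamma/4-4K\sigma)=\gamma JN/2 .
\]
All the tuples of Step 3 are biased for the same pair $(q,u_0)$. This contradicts~\eqref{e:biased}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{main}]
Take $\alpha,\delta,N$ from Lemma~\ref{count}, and let $0<t\le\alpha/K$. An $N$-set has at most $C|\mathcal S|^A\le e^{(h+o(1))N}$ points. Splitting it according to whether $S_N\Psi\ge\gamma N$, we get
\[
Z_N(t\Psi)\le e^{(h+o(1))N}e^{t\gamma N}+e^{(h-\alpha)N}e^{tKN}\le e^{(h+t\gamma+o(1))N}.
\]
Now apply Lemma~\ref{press}.
\end{proof}

\section{Proof of Theorem A}
Define
\[
\OO=\{f\in\PH:\ \Theta(f)<H(f)\}.
\]
This set is open, because $\Theta$ is upper semicontinuous and $H$ is lower semicontinuous. On it $\Theta<\htop$.

\begin{lem}\label{dense}
The set $\OO$ is dense in $\PH$.
\end{lem}
\begin{proof}
By Lemma~\ref{generic}, it suffices to approximate a map $f$ with $H(f)=\htop(f)=:h$. Fix a small $\eps>0$, and take $\rho$, $q_i$, $\omega$ as in section~\ref{s:rand}.

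Let $b:[0,\infty)\to[0,1]$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Choose a unit vector $e_i\in E^c(q_i)$, with either orientation, and extend it to a constant vector field in the normal coordinates at $q_i$. Put
\[
b_i(x)=b\Bigl(\frac{\dist(x,q_i)}{\rho}\Bigr),\qquad
\psi_i(x)=b\Bigl(\frac{\dist(x,q_i)}{3\rho}\Bigr)\,\frac{\langle\exp_{q_i}^{-1}x,\,e_i\rangle}{\rho}.
\]
On the $3\rho$-ball around $q_i$, the function $\psi_i$ is the height along the center, measured in units of $\rho$. Define
\[
P_\omega(x)=\exp_x\Bigl(\eps\rho\sum_i\omega_i\,b_i(x)\,e_i(x)\Bigr),\qquad
\Phi(x,\omega)=\sum_i\omega_i\psi_i(x).
\]
At each point only a bounded number of terms are non-zero. So $P_\omega$ is $C\eps$-close to the identity in $C^1$, and it moves points by at most $C\eps\rho$. Since $E^c$ is continuous, $P_\omega$ is a random shift for $f$, and $P_\omega^{-1}$ is a random shift for $f^{-1}$. The function $\Phi$ is a test function.

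Change $\omega_i$ from $-1$ to $1$ and keep the other signs. If $b_i(x)=0$, the point $P_\omega(x)$ does not move. Otherwise it rises inside the $3\rho$-ball around $q_i$, and $\psi_i(P_\omega x)$ increases by $2\eps b_i(x)+o(1)$. The $\rho$-balls around the points $q_i$ cover $M$. Hence for small $\rho$ and all $x$
\begin{equation}\label{e:mono}
\overline\Phi(x):=\EE\,\Phi(P_\omega x,\omega)=\eps\sum_ib_i(x)+o(1)\ge\eps/2 .
\end{equation}
The function $\Psi(x,\omega)=\overline\Phi(x)-\Phi(P_\omega x,\omega)$ is also a test function.

Let $g=f\circ P_\omega$ and $\bar g=f^{-1}\circ P_\omega^{-1}$. Then $\bar g=P_\omega\circ g^{-1}\circ P_\omega^{-1}$. So for each measure $\nu$ of $g$ we have
\[
h^u\bigl(\bar g,(P_\omega)_*\nu\bigr)=h^s(g,\nu).
\]
Apply Lemma~\ref{main} with $\gamma=\eps/8$ twice: to $f,P_\omega,\Psi$ and to $f^{-1},P_\omega^{-1},\Phi$. There is $t>0$, independent of $\rho$, with the following property. For every small $\rho$ we can choose $\omega$ so that all measures $\nu$ of $g$ satisfy
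\begin{align*}
h^u(g,\nu)+t\int\Psi(x,\omega)\,d\nu(x)&\le h+t\gamma+o(1),\\
h^s(g,\nu)+t\int\Phi(P_\omega x,\omega)\,d\nu(x)&\le h+t\gamma+o(1).
\end{align*}
Adding these inequalities and using~\eqref{e:mono}, we obtain
\[
h^u(g,\nu)+h^s(g,\nu)\le2h-t\eps/4+o(1).
\]
Thus $\Theta(g)\le h-t\eps/8+o(1)$. On the other hand, $g\to f$ in $C^0$ as $\rho\to0$, so $H(g)\ge h-o(1)$. For small $\rho$ the map $g$ belongs to $\OO$, and it is $C\eps$-close to $f$ in $C^1$.
\end{proof}

Two hyperbolic ergodic measures are \emph{homoclinically related} if they have sets of positive measure such that the unstable manifold of any point in either set meets transversally the stable manifold of any point in the other. We need the following uniqueness theorem. It is \cite[Corollary~3.3]{BCS} on surfaces, and it holds in every dimension by the coding of~\cite{BO}; see the discussion in~\cite{BCS} and its use in~\cite{MP}.

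\begin{lem}\label{unique}
Two homoclinically related hyperbolic ergodic measures of maximal entropy of a $C^2$ diffeomorphism coincide.
\end{lem}

\begin{proof}[Proof of Theorem A]
We have shown that $\OO$ is open and dense. Let $f\in\OO$ be $C^2$, and put $\eta=(\htop(f)-\Theta(f))/2>0$. Let $\nu$ be ergodic with $h(f,\nu)\ge\htop(f)-\eta$. By Lemma~\ref{known}(1), applied to $f$ and to $f^{-1}$,
\[
\htop(f)-\eta\le h(f,\nu)\le\min\bigl(h^s(f,\nu),h^u(f,\nu)\bigr)+|\lambda^c(\nu)|\le\Theta(f)+|\lambda^c(\nu)|.
\]
So $|\lambda^c(\nu)|\ge\eta$.

It remains to prove finiteness. By symmetry it is enough to count the ergodic measures of maximal entropy with $\lambda^c\le-\eta$. By the maximal ergodic theorem, each of them gives positive mass to the set
\[
\Gamma=\bigl\{x:\ \|Df^n|_{E^c(x)}\|\le e^{-\eta n/2}\text{ for all }n\ge0\bigr\}.
\]
Because of the domination, the points of $\Gamma$ have stable manifolds of uniform size tangent to $E^s\oplus E^c$ (see~\cite[\S8]{ABC}). Their unstable manifolds are the leaves tangent to $E^u$. Hence there is $r>0$ such that any two of these measures that charge the intersection of $\Gamma$ with the same $r$-ball are homoclinically related. By Lemma~\ref{unique} they coincide. Finitely many $r$-balls cover $M$, and the theorem follows.
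\end{proof}

\section{Proof of Corollary B}
Let $f\in\OO$ be $C^2$. By Theorem~A it has a hyperbolic ergodic measure of maximal entropy. By Katok's theorem (\cite{Kat}; see~\cite{ACW} for a proof in any dimension), it has hyperbolic horseshoes with entropy arbitrarily close to $\htop(f)$. Horseshoes persist under $C^1$-small perturbations, so $\htop$ is lower semicontinuous at $f$. Upper semicontinuity is Lemma~\ref{known}(4). \qed

\section{What if the topology is $C^r$?}
The set $\OO$ is $C^r$-open for every $r$, and smooth maps are $C^1$-dense in it. We do not prove that it is $C^r$-dense for $r>1$. There are two obstacles.
\begin{itemize}
\item Lemma~\ref{horse} relies on Pugh's perturbation, which is small only in $C^1$.
\item In Lemma~\ref{dense} the size $\eps$ is fixed before $\rho$ tends to zero. To make $P_\omega$ small in $C^r$, one would have to take $\eps\ll\rho^{r-1}$. The gain in entropy would then be smaller than the errors of section~\ref{s:rand}.
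\end{itemize}

\end{document}
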